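# Heights of Ideals of Minors and Rank Two Bundles on $\mathbb P^5$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct stable vector bundles of rank two on $\mathbb P^5$ in every positive characteristic. Indecomposable bundles of rank two on $\mathbb P^5$ were previously known only in characteristic two. As a consequence, the height bounds of Faltings and of Eisenbud, Huneke and Ulrich are attained by matrices of rank two over every six-dimensional regular local ring of positive characteristic.

## Introduction

Let $\varphi$ be an $n\times m$ matrix of rank $r$ over a Noetherian local ring, and assume that the ideal $I_r(\varphi)$ of its $r\times r$ minors is proper. Bruns [B] proved that $\operatorname{ht}I_r(\varphi)\le m+n-2r+1$. Over a regular ring more is true. Faltings [F] showed that $\operatorname{ht}I_r(\varphi)\le n$ if the cokernel is torsion free, and Eisenbud, Huneke and Ulrich [EHU, Theorem A] obtained bounds for minors of all sizes, among them
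$$\operatorname{ht}I_r(\varphi)\le\max(m,n).\tag{$*$}$$
They asked for sharp bounds when the rank is small [EHU, Problem 4], and they named Hartshorne's conjecture on complete intersections as the main open problem behind their work.

In rank two these questions are closely related. Localize at a minimal prime of $I_2(\varphi)$, so that the image of $\varphi$ is a rank two bundle on the punctured spectrum. If the dimension is at least two and the bundle is trivial, then $\varphi$ factors through a free module of rank two, and the Eagon–Northcott bound gives $\operatorname{ht}I_2(\varphi)\le\max(m,n)-1$. Thus equality in $(*)$ requires a nontrivial rank two bundle in dimension $\max(m,n)$.

Such bundles are scarce. Hartshorne [Ha1] conjectured that every rank two bundle on $\mathbb P^n$ splits for $n\ge7$, and no indecomposable one is known on $\mathbb P^6$. On $\mathbb P^4$ there is the bundle of Horrocks and Mumford [HM], and Mohan Kumar [MK2] constructed examples in every positive characteristic. On $\mathbb P^5$ there is the bundle found by Tango [T] in 1976, in characteristic two. Mohan Kumar, Peterson and Rao [KPR1] gave a uniform construction of many low rank bundles, but for rank two on $\mathbb P^5$ it again requires characteristic two. To our knowledge no example on $\mathbb P^5$ has been found in any other characteristic; see [RR, Introduction] for a recent account. Our main result removes the restriction on the prime.

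**Theorem A.** *For every prime $p$ there are stable vector bundles of rank two on $\mathbb P^5$ defined over $\mathbb F_p$. There are infinitely many, no two of which become isomorphic after pulling back by finite endomorphisms of $\mathbb P^5$ and twisting.*

Theorem 4.1 and Example 4.2 give a more precise statement, including the Chern classes. The bundles are generated by six homogeneous sections, which is the least number that $(*)$ allows.

**Theorem B.** *Over every six-dimensional regular local ring of characteristic $p>0$ there is an alternating $6\times6$ matrix $\varphi$ of rank two with $\operatorname{ht}I_2(\varphi)=6$. There is also a matrix of rank two with six rows and torsion free cokernel whose ideal of $2\times2$ minors has height six.*

This is proved as Corollary 4.3. The two matrices attain the bound $(*)$ and Faltings' bound, respectively.

One of the six variables can be replaced by the uniformizer of a discrete valuation ring, which may have characteristic zero.

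**Theorem C.** *Let $V$ be a discrete valuation ring with uniformizer $\pi$ and residue characteristic $p>0$, and suppose that $p\in\pi^{2p^3}V$. There is a rank two bundle on $\mathbb P^4_V$ whose generic fiber splits and whose special fiber is indecomposable. It yields a nontrivial rank two bundle on the punctured spectrum of $V[z_1,\dots,z_5]_{(\pi,z_1,\dots,z_5)}$.*

See Theorem 5.1. In equal characteristic, degenerations of this kind were known on $\mathbb P^3$ for all $p$, and on $\mathbb P^4$ for $p=2$ [MK1, KPR2]. Passing to zero loci of sections we obtain:

**Corollary D.** *Let $k$ be an algebraically closed field of characteristic $p>0$.*

(a) *There are smooth irreducible threefolds $X\subset\mathbb P^5_k$ with $\omega_X\cong\mathcal O_X(j)$ for some $j$ that are not complete intersections.*

(b) *There are smooth irreducible surfaces in $\mathbb P^4_k$ that are not complete intersections, but are specializations of smooth complete intersections. The latter can be taken in characteristic $p$ or in characteristic zero.*

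These are Corollaries 4.5 and 5.2. We do not settle Hartshorne's conjecture, which concerns larger dimensions, and we obtain no new indecomposable bundle over a field of characteristic zero.

The proof has two steps. Finite flat group schemes are local complete intersections, and flat limits of subgroup schemes are subgroup schemes. Infinitesimal subgroups of $\mathbb G_a^2$ therefore supply complete families of punctual complete intersections in the plane. In Section 2 we write down such a family over the punctured cone
$$f=w^{q+1}+tu^q-sv^q=0,$$
where $q$ is a power of $p$. With the coordinates $x,y$ of the plane, this gives a local complete intersection of codimension two in a space of dimension six. That space, however, is a singular hypersurface.

The second step removes the singularity without loss of dimension. We raise $u,v,s,t,w$ to a high power $Q$ of $p$, and we substitute $f$ itself for $x$. The equation of the hypersurface becomes $x^Q$. Since our subscheme is killed by a fixed power of $x$, this equation lies in the square of its ideal, and Nakayama's lemma allows us to discard it (Theorem 3.1). Serre's construction then produces the bundle.

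Obtaining bundles from multiple structures goes back to Ferrand [Fe]. The use of Frobenius to pass from a hypersurface to its thickenings appears in [KPR1], and Tango's bundle is itself pulled back from a quadric by an inseparable map [Fa].

We close the introduction with three questions.

**Problem 1:** Theorem 3.1 can absorb two equations, and we use it for only one. Is there a flat family of finite subgroup schemes of $\mathbb G_a^2$ over the punctured spectrum of a complete intersection of codimension two and dimension at least five that does not extend over the closed point? This would be the natural starting point for $\mathbb P^6$ and $\mathbb P^7$.

**Problem 2:** Our Chern classes grow with $p$. Are there stable rank two bundles on $\mathbb P^5$ with the same Chern classes in infinitely many characteristics?

**Problem 3:** Does Theorem C hold when $V$ is unramified?

## 1. Basic Results

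Throughout, $p$ is a prime and $q\ge p$ is a power of $p$. A bundle on projective space *splits* if it is a direct sum of line bundles. A rank two bundle $\mathcal E$ on $\mathbb P^n_k$ is *stable* if $H^0(\mathcal E(-j))=0$ for all $j\ge c_1(\mathcal E)/2$. This condition is unaffected by extension of $k$. We write $\Gamma_*(\mathcal E)=\bigoplus_jH^0(\mathcal E(j))$.

We recall Serre's construction (see [Ha2, §1]) in the generality that we need.

**Proposition 1.1.** *Let $\Lambda$ be a field or a discrete valuation ring, and let $n\ge3$. Let $Y\subset\mathbb P^n_\Lambda$ be a nonempty closed subscheme whose ideal sheaf $\mathcal I$ is generated at each point of $Y$ by a regular sequence of length two. Suppose that $\bigwedge^2(\mathcal I/\mathcal I^2)\cong\mathcal O_Y(-c)$.*

(1) *There is a rank two bundle $\mathcal E$ with determinant $\mathcal O(c)$ and a section with zero scheme $Y$, so that*
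$$0\longrightarrow\mathcal O\longrightarrow\mathcal E\longrightarrow\mathcal I(c)\longrightarrow0\tag{1.1}$$
*is exact. If $\Lambda$ is a field, then $c_2(\mathcal E)=\deg Y$.*

(2) *If $\mathcal E\cong\mathcal O(i)\oplus\mathcal O(j)$, then $i,j\ge0$. If in addition $\Lambda$ is a field, then $i,j>0$.*

*Proof.* We have $\mathcal Hom(\mathcal I(c),\mathcal O)=\mathcal O(-c)$ and
$$\mathcal Ext^1(\mathcal I(c),\mathcal O)\cong\big(\textstyle\bigwedge^2(\mathcal I/\mathcal I^2)\big)^*(-c)\cong\mathcal O_Y.$$
As $H^2(\mathcal O(-c))=0$, the section $1$ of $\mathcal O_Y$ comes from a global extension (1.1). Near a point of $Y$ this extension is isomorphic to the Koszul complex, so $\mathcal E$ is locally free. This gives (1).

In (2) the section is a pair of forms of degrees $i$ and $j$ that defines $Y$. Since $Y$ is nonempty of codimension two, neither form is zero or a unit. $\square$

The following standard consequence of Bertini's argument holds in every characteristic.

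**Proposition 1.2.** *Let $k$ be algebraically closed, let $n=4$ or $5$, and let $\mathcal E$ be an indecomposable rank two bundle on $\mathbb P^n_k$ with first Chern class $c$. For $m\gg0$, the zero scheme $X$ of a general section of $\mathcal E(m)$ is smooth and irreducible of codimension two. It satisfies $\omega_X\cong\mathcal O_X(c+2m-n-1)$ and is not a complete intersection.*

*Proof.* If $\mathcal E(m-1)$ is globally generated, the sections of $\mathcal E(m)$ realize every first order jet at every point. Those that vanish at a given point with differential of rank less than two form a set of codimension $2+(n-1)>n$. Hence $X$ is smooth of codimension two. It is nonempty because $\mathcal E$ does not split, and adjunction gives $\omega_X$.

The Koszul complex shows that $H^i(\mathcal I_X(j))\cong H^i(\mathcal E(j-m-c))$ for $i=1,2$. Taking $i=1$, $j=0$ and $m\gg0$, we see that $X$ is connected. If $X$ were a complete intersection, these groups would vanish for all $j$. By Serre duality $\mathcal E$ would then have no intermediate cohomology in any twist, so it would split by Horrocks' theorem [Ho]. $\square$

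## 2. A Family of Subgroup Schemes of the Plane

Set
$$f=w^{q+1}+tu^q-sv^q,\qquad R=\mathbb F_p[u,v,s,t,w]/(f),\qquad A=R[x,y].$$
The polynomial $f$ is linear in $t$ with relatively prime coefficients, so $R$ is a domain. Let $L$ be its quotient field. Write $\ell=uy-vx$, and let $J$ be the $A$-ideal generated by
$$
\begin{aligned}
g_0&=sy^q-tx^q-w^q\ell,\\
g_1&=sx^{q^2}+wu^{q^2}x^q-u^{q^2+q}\ell,&\qquad g_3&=x^{q^3},\\
g_2&=ty^{q^2}+wv^{q^2}y^q-v^{q^2+q}\ell,&\qquad g_4&=y^{q^3}.
\end{aligned}
$$
Clearly $\sqrt J=(x,y)$.

These polynomials are additive in $(x,y)$. Where $u\neq0$, they will be seen to define the subgroup scheme
$$y=\frac vu\,x+\frac w{u^{q+1}}\,x^q+\frac s{u^{q^2+q+1}}\,x^{q^2},\qquad x^{q^3}=0.$$
The family is a Frobenius-twisted analogue of the three-dimensional Schubert variety in the affine Grassmannian of $\mathrm{GL}_2$. This explains the formulas, but the proofs use only the following identities.

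**Lemma 2.1.** *Set $N=q^3+q^2+q$. There is an element $\lambda\in R$ such that in $A$,*
$$s^{q+1}g_3=s\,g_1^q-w^qu^{q^3}g_1+u^Ng_0,\tag{2.1}$$
$$t^{q+1}g_4=t\,g_2^q-w^qv^{q^3}g_2+v^Ng_0,\tag{2.2}$$
$$s^{q+1}g_2-t^{q+1}g_1=st\,g_0^q+\lambda g_0.\tag{2.3}$$

*Proof.* Write $\alpha=sv^q$ and $\beta=tu^q$, so that $\alpha-\beta=w^{q+1}$. Since $\ell^q=u^qy^q-v^qx^q$, we have
$$s\ell^q+w^{q+1}x^q-w^qu^q\ell=u^qg_0.$$
Moreover $g_1^q=s^qg_3+w^qu^{q^3}x^{q^2}-u^{q^3+q^2}\ell^q$. Therefore
$$
\begin{aligned}
s\,g_1^q-w^qu^{q^3}g_1&=s^{q+1}g_3-u^{q^3+q^2}\big(s\ell^q+w^{q+1}x^q-w^qu^q\ell\big)\\
&=s^{q+1}g_3-u^Ng_0,
\end{aligned}
$$
which is (2.1). The involution
$$\tau:(u,v,s,t,w,x,y)\longmapsto(v,u,-t,-s,-w,y,x)$$
fixes $f$ and $g_0$, and sends $g_1$ to $-g_2$ and $g_3$ to $g_4$. It carries (2.1) to (2.2).

In $s^{q+1}g_2-t^{q+1}g_1-st\,g_0^q$ the terms in $x^{q^2}$ and $y^{q^2}$ cancel, leaving
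$$\big(w\alpha^q+w^{q^2}\beta\big)sy^q-\big(w\beta^q+w^{q^2}\alpha\big)tx^q-\big(\alpha^{q+1}-\beta^{q+1}\big)\ell.\tag{2.4}$$
The first two expressions in parentheses agree, because $w(\alpha-\beta)^q=w^{q^2}(\alpha-\beta)$. Call their common value $\lambda$. Then
$$\lambda w^q=(\alpha-\beta)\alpha^q+(\alpha^q-\beta^q)\beta=\alpha^{q+1}-\beta^{q+1}.$$
Hence (2.4) equals $\lambda g_0$. $\square$

To each $h\in\{u,s,t,v\}$ we attach a pair of generators and an element $\omega_h$ of $\bigwedge^2(J/J^2)_h$:

| $h$ | pair | $\omega_h$ |
|---|---|---|
| $u$ | $g_1,\ g_3$ | $u^{-N}\,g_1\wedge g_3$ |
| $s$ | $g_1,\ g_0$ | $s^{-q-1}\,g_1\wedge g_0$ |
| $t$ | $g_2,\ g_0$ | $t^{-q-1}\,g_2\wedge g_0$ |
| $v$ | $g_2,\ g_4$ | $v^{-N}\,g_2\wedge g_4$ |

**Theorem 2.2.** *Let $U=\operatorname{Spec}(A/J)\setminus V(u,v,s,t)$.*

(1) *For each $h\in\{u,s,t,v\}$, the corresponding pair is a regular sequence generating $J_h$, and $(A/J)_h$ is a free $R_h$-module of rank $q^3$.*

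(2) *The four elements $\omega_h$ glue to a generator $\omega$ of $\bigwedge^2(J/J^2)$ on $U$.*

*Proof.* In $L[x,y]$, the identities (2.1), (2.3) and (2.2) give in turn
$$(g_1,g_3)=(g_1,g_0)=(g_2,g_0)=(g_2,g_4).$$
So each pair generates $JL[x,y]$.

Let $J'\subset J_h$ be the $A_h$-ideal generated by the pair belonging to $h$. We claim that $A_h/J'$ is free of rank $q^3$ over $R_h$. Using $\tau$, we may assume that $h=u$ or $h=s$.

If $h=u$, then $g_1$ is a unit times $y$ plus a polynomial in $x$. Hence $A_u/J'\cong R_u[x]/(x^{q^3})$.

If $h=s$, order the monomials in $x,y$ by degree and then lexicographically with $y>x$. The leading terms of $g_1$ and $g_0$ are $sx^{q^2}$ and $sy^q$. These have unit coefficients and relatively prime monomials, so the pair is a Gröbner basis. Thus the monomials $x^iy^j$ with $i<q^2$ and $j<q$ form an $R_s$-basis of $A_s/J'$. This proves the claim.

Now $J_h/J'$ is a torsion $R_h$-submodule of the free module $A_h/J'$, so $J_h=J'$. This ideal has height two in a Cohen–Macaulay ring, and therefore the pair is a regular sequence. This proves (1).

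By (1), $\bigwedge^2(J/J^2)_h$ is free over $(A/J)_h$ with basis $\omega_h$. In particular it is torsion free over $R_h$. To see that the $\omega_h$ agree on overlaps, it thus suffices to compare them after tensoring with $L$. Since $q\ge2$, the $q$th powers of the $g_i$ lie in $J^2$, and Lemma 2.1 gives
$$
\begin{aligned}
s^{q+1}\,g_1\wedge g_3&=u^N\,g_1\wedge g_0,\\
t^{q+1}\,g_2\wedge g_4&=v^N\,g_2\wedge g_0,\\
s^{q+1}\,g_2\wedge g_0&=t^{q+1}\,g_1\wedge g_0.
\end{aligned}
$$
These say that $\omega_u=\omega_s$, $\omega_v=\omega_t$ and $\omega_t=\omega_s$. $\square$

**Remark 2.3.** The construction is homogeneous for a three-parameter family of gradings. Given integers $a,b,d$, set $\theta=a+b+(q+1)d$ and
$$
\begin{aligned}
|x|&=a,&\quad |u|&=a+d,&\quad |s|&=\theta+qa+q^2d,&\quad |w|&=\theta,\\
|y|&=b,&\quad |v|&=b+d,&\quad |t|&=\theta+qb+q^2d.
\end{aligned}
$$
Comparing terms, one finds that $\ell$, $f$ and the $g_i$ are homogeneous, with
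$$|\ell|=a+b+d,\qquad |f|=(q+1)\theta,\qquad |g_0|=\theta+q(a+b)+q^2d,$$
$$|g_1|=\theta+(q^2+q)a+q^2d,\qquad |g_2|=\theta+(q^2+q)b+q^2d.$$
Hence $\omega$ is homogeneous of degree
$$\gamma:=|g_1|+|g_0|-(q+1)|s|=a+b-(q^3-1)d.$$

## 3. Absorbing the Equations of the Base

The ring $A$ has dimension six but is not regular. The next theorem moves $J$ into a regular ring of the same dimension. It applies whenever the base has at most as many equations as the fibers have coordinates, so we state it in general.

**Theorem 3.1.** *Let $e\le g$, let*
$$B=\big(\mathbb F_p[u_1,\dots,u_n]/(f_1,\dots,f_e)\big)[x_1,\dots,x_g],$$
*and let $\mathfrak b$ be a $B$-ideal with $(x_1^M,\dots,x_g^M)\subset\mathfrak b\subset(x_1,\dots,x_g)$. Suppose that $\mathfrak b/\mathfrak b^2$ is locally free of rank $g$ on an open set $W\subset\operatorname{Spec}(B/\mathfrak b)$. Let $S$ be a Cohen–Macaulay ring with elements $\zeta_1,\dots,\zeta_n,\xi_1,\dots,\xi_g$ such that*

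(i) *the ideal $(\xi_1,\dots,\xi_g)$ has height $g$;*

(ii) *$\xi_i=f_i(\zeta_1,\dots,\zeta_n)$ in $S/pS$ for $i\le e$;*

(iii) *$p\in(\xi_1^M,\dots,\xi_g^M)^2$.*

*Let $Q\ge2M$ be a power of $p$, and set $K=(p,\xi_1^Q,\dots,\xi_e^Q)$. Then $u_i\mapsto\zeta_i^Q$, $x_i\mapsto\xi_i$ defines a homomorphism $B\to S/K$.*

*The preimage $I\subset S$ of $\mathfrak b\cdot(S/K)$ has the same radical as $(\xi_1,\dots,\xi_g)$. At every point of $\operatorname{Spec}(S/I)$ lying over $W$, the ideal $I$ is generated by a regular sequence of length $g$, and the natural map*
$$\mathfrak b/\mathfrak b^2\otimes_{B/\mathfrak b}S/I\longrightarrow I/I^2\tag{3.1}$$
*is an isomorphism.*

*Proof.* The ring $S/K$ has characteristic $p$, and in it $f_i(\zeta^Q)=f_i(\zeta)^Q=\xi_i^Q=0$ for $i\le e$. So the homomorphism exists. We have
$$(\xi_1^M,\dots,\xi_g^M)\subset I\subset(\xi_1,\dots,\xi_g),$$
which gives the statement on radicals.

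The first inclusion, together with (iii) and $Q\ge2M$, shows that $K\subset I^2$. Hence $I/I^2=(I/K)/(I/K)^2$, and the map (3.1) is defined and surjective.

At a prime $P\supset I$ lying over $W$, Nakayama's lemma now shows that $I_P$ is generated by $g$ elements. Its height is at least $g$ and $S$ is Cohen–Macaulay, so these elements form a regular sequence. Thus at $P$ the map (3.1) is a surjection between free modules of rank $g$, hence an isomorphism. $\square$

We apply this to the ideal $J$ of Section 2, with $e=1$, $g=2$, $M=q^3$ and $Q=q^4$. To preserve a grading we need one linear condition. Call a triple of integers $(a,b,d)$ *admissible* if $a>0$, $b\ge0$, $d>0$ and, in the notation of Remark 2.3,
$$(q+1)\theta=q^4a.\tag{3.2}$$
Equivalently, for some integer $m>0$,
$$a=(q+1)m,\qquad b=(q^4-q-1)m-(q+1)d.\tag{3.3}$$
For an admissible triple the degrees of $u,v,s,t,w$ are positive. We consider two situations.

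*Case 1:* $b>0$. Let $k$ be a field of characteristic $p$, and set $S=k[z_0,\dots,z_5]$ and $\eta=z_0^{q^4b}$.

*Case 2:* $b=0$. Let $V$ be a discrete valuation ring with uniformizer $\pi$ such that $p\in\pi^{2q^3}V$, and set $S=V[z_1,\dots,z_5]$ and $\eta=\pi$.

In both cases the $z_i$ have degree one. We read $f$ and the $g_i$ as polynomials with integer coefficients in $(u,v,s,t,w)$ and $(u,v,s,t,w,x,y)$, respectively, and define
$$\zeta=\big(z_1^{|u|},\,z_2^{|v|},\,z_3^{|s|},\,z_4^{|t|},\,z_5^{|w|}\big),\qquad F=f(\zeta),$$
$$G_i=g_i\big(\zeta_1^{q^4},\dots,\zeta_5^{q^4},F,\eta\big)\qquad(0\le i\le4).$$

**Corollary 3.2.** *In either case the $G_i$ are homogeneous. They define a nonempty local complete intersection $Y\subset\operatorname{Proj}S$ of codimension two, with support $V(F,\eta)$. Its ideal sheaf satisfies*
$$\textstyle\bigwedge^2(\mathcal I/\mathcal I^2)\cong\mathcal O_Y(-q^4\gamma).$$

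*Proof.* By (3.2) the form $F$ has degree $q^4a$, and $\eta$ has degree $q^4b$. Thus the substitution defining the $G_i$ multiplies all degrees by $q^4$.

Apply Theorem 3.1 with $B=A$, $\mathfrak b=J$, $W=U$ and $(\xi_1,\xi_2)=(F,\eta)$. Condition (i) holds because $F$ is monic in $z_5$. Conditions (ii) and (iii) hold by construction, and $q^4\ge2q^3$. The ideal $K=(p,F^{q^4})$ lies in $(G_3,G_4)=(F^{q^3},\eta^{q^3})$, so $I=(G_0,\dots,G_4)$.

A prime containing $F,\eta,z_1,z_2,z_3,z_4$ contains all the variables. Hence every prime containing $I$, but not all the variables, lies over $U$. By Theorems 2.2 and 3.1, $I$ is a complete intersection of height two at these primes, and the image of $\omega$ generates $\bigwedge^2(I/I^2)$ there. This image is homogeneous of degree $q^4\gamma$, so it gives the asserted isomorphism. $\square$

## 4. Bundles on $\mathbb P^5$ and Ideals of Minors

Let $k$ be a field of characteristic $p$, and let $(a,b,d)$ be admissible with $b>0$. Corollary 3.2 and Proposition 1.1, applied over $\mathbb F_p$, give a rank two bundle on $\mathbb P^5_{\mathbb F_p}$. We write $\mathcal E=\mathcal E(a,b,d)$ for its pullback to $\mathbb P^5_k$. Recall that $\gamma=a+b-(q^3-1)d$.

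**Theorem 4.1.** *The bundle $\mathcal E$ has the following properties.*

(1) *Its Chern classes are $c_1=q^4\gamma$ and $c_2=q^{11}ab$.*

(2) *It is a quotient of a direct sum of six line bundles.*

(3) *If $\gamma\le\min(a,b)$, then $H^0(\mathcal E)\neq0$, $H^0(\mathcal E(-1))=0$, and $\mathcal E$ is indecomposable.*

(4) *If $0<\gamma\le\min(a,b)$, then $\mathcal E$ is stable.*

*Proof.* For (1) it remains to compute $\deg Y$. Let $P$ be a minimal prime of $(F,\eta)$. Since $F$ does not involve $z_0$ and is not divisible by $z_1$, we have $z_1\notin P$. By Theorems 2.2 and 3.1, $I_P=(G_1,F^{q^3})_P$. Modulo $F$, the element $G_1$ is a unit of $S_P$ times $\eta$. Therefore
$$\operatorname{length}(S/I)_P=q^3\operatorname{length}\big(S/(F,\eta)\big)_P.$$
Bézout's theorem gives $\deg Y=q^3\cdot q^4a\cdot q^4b$.

For (2), line bundles on $\mathbb P^5$ have no first cohomology. So in the sequence (1.1) the forms $G_0,\dots,G_4$ lift to homogeneous elements $\sigma_0,\dots,\sigma_4$ of $\Gamma_*(\mathcal E)$. Together with the section $\sigma_5$ that defines $Y$, they generate $\mathcal E$.

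For (3), the saturation of $I$ lies in the saturated ideal $(F,\eta)$, which contains no nonzero form of degree less than $q^4\min(a,b)$. Hence
$$H^0(\mathcal E(-1))=H^0(\mathcal I(q^4\gamma-1))=0.$$
By Proposition 1.1(2), $\mathcal E$ cannot split. Part (4) follows, because in that case $c_1>0$ and $H^0(\mathcal E(-j))=0$ for all $j\ge1$. $\square$

**Example 4.2.** For $j\ge0$ take
$$m=q+(q^2+1)j,\qquad d=q^2-1+q^3j$$
in (3.3). Then
$$
\begin{aligned}
a&=q(q+1)+(q+1)(q^2+1)\,j,\\
b&=(q^5-q^3-2q^2+1)+(q^6-2q^3-q^2-q-1)\,j,\\
\gamma&=q\big(q^3m-(q^2+1)d\big)=q.
\end{aligned}
$$
For $q\ge2$, both $a$ and $b$ exceed $q$ and increase strictly with $j$. We obtain stable bundles $\mathcal E_j$ on $\mathbb P^5$ with $c_1=q^5$ and $c_2=q^{11}ab$. For instance, $q=3$ and $j=0$ give $(a,b,d)=(12,199,8)$.

*Proof of Theorem A.* It remains to distinguish the bundles $\mathcal E_j$. Let $\rho$ be a finite endomorphism of $\mathbb P^5$, given by forms of degree $\delta$. The corresponding map $S\to S$ is finite and free. The extension of $\Gamma_*(\mathcal E_j)$ along this map therefore has depth at least two, and so equals $\Gamma_*(\rho^*\mathcal E_j)$. In particular this module again begins in degree zero. Also $\rho^*$ multiplies $c_1$ by $\delta$ and $c_2$ by $\delta^2$.

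Suppose that $\rho^*\mathcal E_j\cong(\rho'^*\mathcal E_{j'})(n)$. Comparing initial degrees gives $n=0$. Comparing the ratios $c_1^2/c_2=1/(qab)$ then gives $j=j'$. $\square$

**Corollary 4.3.** *Let $T$ be a six-dimensional regular local ring of characteristic $p$.*

(1) *There is an alternating $6\times6$ matrix $\varphi$ of rank two over $T$ with $\operatorname{ht}I_2(\varphi)=6$.*

(2) *There is a matrix $\psi$ of rank two over $T$, with six rows and torsion free cokernel, such that $\operatorname{ht}I_2(\psi)=6$.*

*Proof.* We first work over $S=\mathbb F_p[z_0,\dots,z_5]$, with irrelevant ideal $\mathfrak m$. Take $\mathcal E=\mathcal E_0$, with the generators $\sigma_0,\dots,\sigma_5$ from the proof of Theorem 4.1.

The products $\sigma_i\wedge\sigma_j$ are forms in $S$, and the matrix $\varphi=(\sigma_i\wedge\sigma_j)$ has rank exactly two at every point of $\mathbb P^5$. No entry is a nonzero constant, since otherwise two of the $\sigma_i$ would split $\mathcal E$. Hence $\varphi$ has rank two and $I_2(\varphi)$ is $\mathfrak m$-primary.

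The map $\Gamma_*(\mathcal E)\to S^6$, $\sigma\mapsto(\sigma_i\wedge\sigma)_i$, is injective, and it splits locally off $\mathfrak m$. Its source has depth at least two. Its cokernel is therefore locally free off $\mathfrak m$ and has positive depth, so it is torsion free. Let $\psi$ be the composite of this map with a homogeneous free cover of $\Gamma_*(\mathcal E)$. Then $\psi$ has rank two and $I_2(\psi)\supset I_2(\varphi)$. If $I_2(\psi)$ were the unit ideal, $\Gamma_*(\mathcal E)$ would be free. Hence $I_2(\psi)$ is $\mathfrak m$-primary.

A regular system of parameters of $T$ defines a flat local map $S_{\mathfrak m}\to T$ whose closed fiber is a field. All the properties just established are preserved by this map. $\square$

**Remark 4.4.** Problem 4 of [EHU] asks in particular whether $\operatorname{ht}I_2\le3$ for $4\times4$ matrices of rank two over a regular local ring. In this smaller size, the four-generated bundles on $\mathbb P^3$ used in [KPR1] already give a negative answer, in any characteristic. For example, the alternating matrix with
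$$\varphi_{12}=z_1^2,\quad\varphi_{34}=z_2^2,\quad\varphi_{13}=z_3^2,\quad\varphi_{24}=z_4^2,$$
$$\varphi_{14}=z_3z_4+z_1z_2,\quad\varphi_{23}=z_3z_4-z_1z_2$$
has Pfaffian zero and $\operatorname{ht}I_2(\varphi)=4$.

**Corollary 4.5.** *If $k$ is algebraically closed of characteristic $p$, then for all $m\gg0$ there is a smooth irreducible threefold $X\subset\mathbb P^5_k$ with $\omega_X\cong\mathcal O_X(p^5+2m-6)$ that is not a complete intersection.*

*Proof.* Apply Proposition 1.2 to $\mathcal E_0$, with $q=p$. $\square$

## 5. Some Results over Discrete Valuation Rings

We now use Case 2 of Corollary 3.2. Let $V$ be a discrete valuation ring with uniformizer $\pi$ and residue field $k$, and suppose that $p\in\pi^{2q^3}V$. This holds if $V$ has characteristic $p$, and also if $V$ has mixed characteristic and ramification index at least $2q^3$. The triple
$$(a,b,d)=\big((q+1)^2,\ 0,\ q^4-q-1\big)$$
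is admissible, as one sees by taking $m=q+1$ in (3.3). For this triple
$$c:=q^4\gamma=q^4\big((q+1)^2-(q^3-1)(q^4-q-1)\big)<0.$$
Let $\mathcal F$ be the rank two bundle on $\mathbb P^4_V$ given by Corollary 3.2 and Proposition 1.1. Theorem C is the case $q=p$ of the following result.

**Theorem 5.1.** *Write $S=V[z_1,\dots,z_5]$ and $\mathfrak m=(\pi,z_1,\dots,z_5)$.*

(1) *The generic fiber of $\mathcal F$ is $\mathcal O\oplus\mathcal O(c)$.*

(2) *The special fiber $\mathcal F_k$ is indecomposable.*

(3) *The $S_{\mathfrak m}$-module $\Gamma_*(\mathcal F)_{\mathfrak m}$ is reflexive of rank two and locally free on the punctured spectrum, but not free.*

*Proof.* The scheme $Y$ is supported in the special fiber. On the generic fiber, (1.1) is therefore an extension of $\mathcal O(c)$ by $\mathcal O$, and it splits. This is (1). On the other hand $\mathcal F$ itself does not split, by Proposition 1.1(2) and the inequality $c<0$.

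Suppose that $\mathcal F_k\cong\mathcal O(i)\oplus\mathcal O(j)$. For every $n$, the module $H^1(\mathcal F(n))/\pi H^1(\mathcal F(n))$ embeds in $H^1(\mathcal F_k(n))=0$. By Nakayama's lemma $H^1(\mathcal F(n))=0$, so all sections of $\mathcal F_k(n)$ lift to $\mathcal F(n)$. Thus the splitting lifts to a map $\mathcal O(i)\oplus\mathcal O(j)\to\mathcal F$. The locus where this map is not an isomorphism is closed and misses the special fiber, so it is empty by properness. This contradiction proves (2).

The graded module $\Gamma_*(\mathcal F)$ is finitely generated and reflexive. It is free at every prime not containing all the $z_i$, because $\mathcal F$ is a bundle. It is free after inverting $\pi$, by (1). If it were free at $\mathfrak m$, then it would be a free graded $S$-module, and $\mathcal F$ would split. This proves (3). $\square$

**Corollary 5.2.** *Assume that $k$ is algebraically closed. For all $m\gg0$ there is a closed subscheme of $\mathbb P^4_V$, smooth over $V$, whose generic fiber is a complete intersection of type $(m,m+c)$ and whose special fiber is an irreducible surface that is not a complete intersection.*

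*Proof.* Choose a section of $\mathcal F_k(m)$ as in Proposition 1.2. Since $H^1(\mathcal F(m))=0$ for $m\gg0$, it lifts to a section of $\mathcal F(m)$. By the Jacobian criterion, the zero scheme of the lift is smooth over $V$ of relative dimension two along the special fiber. By properness this holds everywhere. Theorem 5.1(1) identifies the generic fiber. $\square$
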